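\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs,enumitem}
\usepackage[left=3.5cm,top=2.5cm,right=3.5cm,bottom=3cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{subsubsection}
\newtheorem{introthm}{Theorem}
\newtheorem{prp}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\newtheorem*{introeg}{Example}

\newcommand{\defnword}[1]{\textbf{#1}}
\newcommand{\on}[1]{\operatorname{#1}}
\newcommand{\Int}{\mathbb{Z}}
\newcommand{\Rat}{\mathbb{Q}}
\newcommand{\Comp}{\mathbb{C}}
\newcommand{\Field}{\mathbb{F}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Pj}{\mathbb{P}}
\newcommand{\Rg}{\mathscr{O}}
\newcommand{\Sh}{\on{Sh}}
\newcommand{\Gal}{\on{Gal}}
\newcommand{\Spec}{\on{Spec}}
\newcommand{\Fr}{\on{Fr}}
\newcommand{\tr}{\on{tr}}
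\newcommand{\ad}{\mathrm{ad}}
\newcommand{\qf}{\mathfrak{q}}
\newcommand{\Ls}{\mathscr{L}}
\newcommand{\Fb}{\overline{F}}

\begin{document}
\title[Polylogarithmic bounds for integral points]{Polylogarithmic Bounds for Integral Points on Shimura Varieties and Moduli Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Shimura varieties; integral points; Shafarevich conjecture; $\ell$-adic local systems; larger sieve}
\subjclass{11G18, 11G35, 14G05}

\begin{abstract}
We show that a Shimura variety of neat level and arbitrary type has $O((\log B)^\kappa)$ $S$-integral points of height at most $B$. The exponent depends neither on $S$ nor on the number field. The same bound holds for the base of any smooth projective family with quasi-finite period map. In this generality the known bound was $O_\varepsilon(B^\varepsilon)$. Both results come from a polylogarithmic bound, uniform in the representation, for the rational points at which an $\ell$-adic local system specializes to a given Galois representation.

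\medskip
\noindent\textsc{R\'esum\'e.} Nous montrons qu'une vari\'et\'e de Shimura de niveau net et de type quelconque poss\`ede $O((\log B)^\kappa)$ points $S$-entiers de hauteur au plus $B$, l'exposant ne d\'ependant ni de $S$ ni du corps de nombres. Il en va de m\^eme pour la base de toute famille projective et lisse dont l'application des p\'eriodes est quasi-finie. Ces \'enonc\'es r\'esultent d'une majoration uniforme pour les points rationnels o\`u un syst\`eme local $\ell$-adique se sp\'ecialise en une repr\'esentation galoisienne donn\'ee.
\end{abstract}

\maketitle

\section*{Introduction}

\subsubsection*{Shimura varieties and their integral points}
The subject of this paper is the number of integral points of bounded height on a Shimura variety. Let $(G,X)$ be a Shimura datum with reflex field $E$, let $K\subset G(\Aff_f)$ be a neat compact open subgroup, and let $\Sh_K$ be the canonical model over $E$.

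For data of Hodge type the picture is complete. The variety has an integral model that is finite over a Siegel moduli scheme. Madapusi Pera~\cite{MP} compactified this model, proved that it is projective exactly when $G^{\ad}$ is anisotropic, and deduced Morita's conjecture on good reduction. An $S$-integral point of the model gives an abelian variety with good reduction outside $S$, so there are finitely many such points by Faltings's theorem~\cite{Fa}. For data of abelian type, cf.~\cite{Ul}.

The conjectures of Lang and Vojta predict the same finiteness for every Shimura datum. In general, however, there are no abelian varieties to which Faltings's theorem could be applied.

\begin{introeg}
Let $G$ be the restriction of scalars of an adjoint group of type $E_7$ over a real quadratic field, which is Hermitian at one real place and compact at the other. Then $\Sh_K$ is smooth and projective of dimension $27$. As far as we know, its points over a given number field have not even been shown to be non-dense for the Zariski topology.
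\end{introeg}

\subsubsection*{Known results}
Bakker, Shankar and Tsimerman have constructed integral canonical models of all Shimura varieties at large primes~\cite{BST1}, and have proved finiteness results for their points over global function fields~\cite{BST2}. Over number fields, the $p$-adic method of Lawrence and Venkatesh~\cite{LV} gives non-density when the base is small compared with the period domain. It does not apply to a Shimura variety, whose period map is a local isomorphism.

The best general result known to us is a counting theorem. Ellenberg, Lawrence and Venkatesh~\cite{ELV} proved that the base of a smooth projective family with quasi-finite period map has $O_\varepsilon(B^\varepsilon)$ $S$-integral points of height at most $B$, for every $\varepsilon>0$. Brunebarbe and Maculan~\cite{BM} extended this to varieties with large fundamental group, a class that contains the Shimura varieties, and Chiu~\cite{Ch} treated mixed period maps.

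\subsubsection*{The main result}
We replace $B^\varepsilon$ with a fixed power of $\log B$. In the theorems below, $F$ is a number field, $S$ is a finite set of primes of $F$, $H$ is the multiplicative height attached to a locally closed embedding in projective space, and $B\geq 3$.

\begin{introthm}\label{shimura}
Let $(G,X)$ be any Shimura datum, let $K$ be neat, and suppose that $F\supset E$. Let $\mathcal{S}$ be any model of $\Sh_{K,F}$ over $\Rg_{F,S}$. Then there is a constant $c$ such that, for all $B$,
\[
 \#\{x\in\mathcal{S}(\Rg_{F,S}):\;H(x)\leq B\}\leq c(\log B)^{\kappa}.
\]
The exponent $\kappa$ depends only on $\dim G^{\ad}$. If $G^{\ad}$ is anisotropic, such a bound holds for all of $\Sh_K(F)$.
\end{introthm}

The independence of $\kappa$ from $F$ and $S$ separates these varieties from tori and abelian varieties. Those also have polylogarithmically many integral points, but with an exponent that is unbounded as $F$ and $S$ grow.

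\subsubsection*{Families of varieties}
The proof does not use Hecke correspondences, and it works in the generality of~\cite{ELV}.

\begin{introthm}\label{families}
Let $V$ be a connected quasi-projective variety over $F\subset\Comp$, let $\mathcal{V}$ be a model of it over $\Rg_{F,S}$, and let $f:Y\to V$ be a smooth projective morphism. Fix $i\geq 0$. Then the points of $\mathcal{V}(\Rg_{F,S})$ of height at most $B$ lie on at most $c(\log B)^\kappa$ irreducible subvarieties of $V_{\Fb}$, each contained in a fiber of the period map of $R^if_*\Int$. Here $c$ is independent of $B$, and $\kappa$ depends only on $\dim V$ and the $i^{\text{th}}$ Betti number of the fibers.

In particular, if the period map has discrete fibers, there are at most $c(\log B)^\kappa$ such points.
\end{introthm}

Here is a concrete case.

\begin{introthm}\label{hypersurfaces}
Fix $n\geq 2$ and $d\geq 3$ with $(n,d)\neq(3,3)$. Consider the forms of degree $d$ in $n+1$ variables, with integer coefficients of absolute value at most $B$, that define smooth hypersurfaces over $\Rat$. There is an exponent $\kappa=\kappa(n,d)$ such that:
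\begin{enumerate}
\item The hypersurfaces that are smooth over $\Int[1/N]$ fall into at most $c(n,d,N)(\log B)^\kappa$ orbits of $\on{PGL}_{n+1}(\overline{\Rat})$.
\item The hypersurfaces with any given zeta function, up to finitely many Euler factors, fall into at most $c(n,d)(\log B)^\kappa$ such orbits.
\end{enumerate}
\end{introthm}

\subsubsection*{Points with a given Galois representation}
All three theorems come from a statement about \emph{rational} points. Let $V\subset\Pj^n_F$ be locally closed, and let $\Ls$ be an $\ell$-adic local system of rank $r$ on a model of $V$ over $\Rg_F[1/N]$, with $\ell\mid N$. Its stalk at $x\in V(F)$ is a representation $\rho_x$ of $\Gal(\Fb/F)$.

Let $Z\subset V_{\Fb}$ be an irreducible subvariety. We say that $\Ls$ is \defnword{quasi-unipotent on $Z$} if the Zariski closure of its monodromy group on the smooth locus of $Z$ has unipotent identity component. This is automatic when $Z$ is a point.

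\begin{introthm}\label{main}
There are constants $\kappa=\kappa(\dim V,r)$ and $c=c(V,\Ls)$ with the following property. For every $B$ and every semi-simple representation $\rho$ of $\Gal(\Fb/F)$, the set
\[
 \{x\in V(F):\;H(x)\leq B,\;\rho_x^{\mathrm{ss}}\simeq\rho\}
\]
is contained in a union of irreducible closed subvarieties $Z_j\subset V_{\Fb}$ such that $\Ls$ is quasi-unipotent on each $Z_j$, and $\sum_j\deg Z_j\leq c(\log B)^\kappa$.
\end{introthm}

The constants do not depend on $\rho$, and $\Ls$ need not be of geometric origin or belong to a compatible system. For families of abelian varieties, polylogarithmic bounds for the size of an isogeny class go back to the estimates of Masser and W\"ustholz~\cite{MW}.

\subsubsection*{What remains open}
These results fall short of the expected finiteness. We do not prove the Shafarevich conjecture for exceptional Shimura varieties, nor that points with the same Galois representation are Hecke translates of one another.

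\subsubsection*{The main difficulty}
Points with the same Galois representation have the same Frobenius polynomial at each prime $\qf$ of good reduction. If the monodromy is not quasi-unipotent, this confines their reductions to a proportion $(N\qf)^{-\eta}$ of the available residue classes. A sieve then places the points on a hypersurface whose degree is a power of $\log B$.

The trouble comes in repeating the step. One has to work on a subvariety $W$ that depends on $B$, and to know the monodromy of its reduction at primes that are no larger than a power of $\deg W\cdot\log B$. Monodromy can be lost on reduction: Siegel varieties in characteristic $p$ contain curves along which the Frobenius polynomial is constant. Even in characteristic $0$, the monodromy group of $W$ can have large index in that of $V$.

Two observations deal with this. First, we measure the distribution of Frobenius classes in a compact Lie group, and not modulo powers of $\ell$. Only the Zariski closure of the monodromy group then matters, and its index plays no role. Second, we may assume that $W$ is determined by interpolation through the points being counted, since otherwise the required hypersurface already exists. Then $W$ has equations of small height. This lets us sweep it out by curves that retain its full monodromy modulo all but a few primes.

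\subsubsection*{Ingredients for the proof of Theorem~\ref{main}}
In \S\ref{sec:curves} we bound the number of points with a given Frobenius polynomial on a curve over a finite field. This is a uniform consequence of Deligne's equidistribution method~\cite{De1,KS} and of Lafforgue's purity theorem~\cite{La}. In \S\ref{sec:pencil} we construct the family of curves on $W$.

The sieve is in \S\ref{sec:sieve}. It is a variant of the polynomial method of Walsh~\cite{Wa}, who showed that sets occupying few residue classes lie essentially on hypersurfaces of polylogarithmic degree; cf.\ also~\cite{HV}. The idea of combining Gallagher's larger sieve~\cite{Ga} with the equidistribution of Frobenius classes, to get polylogarithmic bounds in one-parameter families, is due to Ellenberg, Elsholtz, Hall and Kowalski~\cite{EEHK}.

The theorems are deduced in \S\ref{sec:counting}. As in~\cite{Fa,LV}, we pass from a single representation to all integral points by means of Faltings's finiteness lemma. Two standard auxiliary facts are proved in the appendix.

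\section*{Conventions}
\begin{enumerate}[itemsep=0.05in]
\item A \defnword{model} is separated and of finite type over its base.
\item An \defnword{$\ell$-adic local system} is a lisse $\Rat_\ell$-sheaf that comes from a lisse $\Int_\ell$-sheaf. Frobenius elements are geometric. The \defnword{Frobenius polynomial} at a point over a finite field is the characteristic polynomial of Frobenius on the stalk.
\item We write $h=\log H$ for the absolute logarithmic height. For $a\in F^m$, we set $h(a)=h(1:a_1:\dots:a_m)$. By the product formula, every $\alpha\in F^\times$ satisfies
\begin{equation}\tag{$*$}\label{product}
 \sum_{\qf:\;\on{ord}_{\qf}(\alpha)\neq 0}\log N\qf\leq 2[F:\Rat]\,h(\alpha).
\end{equation}
\item The degree of a subvariety of affine or projective space is that of its projective closure.
\end{enumerate}

\section{Frobenius classes on curves}\label{sec:curves}

\subsection{Characteristic polynomials on compact groups}

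\subsubsection{}
For $u$ in the unitary group $\on{U}(s)$, set $e_i(u)=\tr\wedge^iu$. For $a\in\on{U}(s)$, set
\[
 \varphi_a(u)=4^{-s-1}\sum_{i=1}^s|e_i(u)-e_i(a)|^2.
\]
This is a class function on $\on{U}(s)$ with values in $[0,1]$. It vanishes exactly when $u$ and $a$ have the same characteristic polynomial.

\begin{lem}\label{lem:smallball}
There are $c,\alpha>0$, depending only on $s$, with the following property. Let $M\subset\on{U}(s)$ be a non-trivial closed connected semi-simple subgroup with Haar probability measure $dk$. Let $u\in\on{U}(s)$ normalize $M$. Then, for all $a\in\on{U}(s)$ and all integers $J\geq 1$,
\[
 \int_M\bigl(1-\varphi_a(uk)\bigr)^J\,dk\leq cJ^{-\alpha}.
\]
\end{lem}
\begin{proof}
There are finitely many compact semi-simple Lie algebras of dimension at most $s^2$, and each has finitely many representations of dimension $s$. So there are finitely many $M$ up to conjugacy, and we may fix one.

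An automorphism of a non-zero semi-simple Lie algebra fixes a non-zero vector~\cite{BoM}. Hence $u$ commutes with a non-trivial one-parameter subgroup $\lambda(t)$ of $M$. Diagonalizing the two together, we see that the characteristic polynomial of $u\lambda(t)$ is not constant. Therefore $k\mapsto\varphi_a(uk)$ is not identically zero.

As $(u,a)$ varies, these functions form a compact set of non-zero elements in a finite dimensional space of real analytic functions on $M$. By~\eqref{lem:sublevel}, the set where $\varphi_a(uk)\leq\varepsilon$ has measure at most $c'\varepsilon^\beta$, with $c',\beta>0$ independent of $u$, $a$ and $\varepsilon$. So the integral is at most $c'\varepsilon^\beta+e^{-J\varepsilon}$. Take $\varepsilon=J^{-1/2}$.
\end{proof}

\subsection{Points with a given Frobenius polynomial}

\subsubsection{}\label{facts}
Let $C$ be a smooth, affine, geometrically connected curve over $\Field_q$, with $\ell\nmid q$. Set $b(C)=1-\chi_c(C_{\overline{\Field}_q})$, and fix an isomorphism $\overline{\Rat}_\ell\simeq\Comp$. We will use the following facts about a lisse $\overline{\Rat}_\ell$-sheaf $\mathscr{F}$ on $C$.
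\begin{enumerate}[itemsep=0.05in]
\item\label{fact:pure} If $\mathscr{F}$ is irreducible, then its twist by some character of $\Gal(\overline{\Field}_q/\Field_q)$ has determinant of finite order~\cite[1.3.4]{De1}. This twist is pure of weight $0$~\cite[Th\'eor\`eme VII.6]{La}.
\item\label{fact:ss} If $\mathscr{F}$ is irreducible, the Zariski closure of its geometric monodromy group has semi-simple identity component~\cite[1.3.9]{De1}.
\item\label{fact:weil} If $\mathscr{F}$ is pure of weight $0$, the eigenvalues of Frobenius on $H^1_c(C_{\overline{\Field}_q},\mathscr{F})$ have absolute value at most $\sqrt{q}$~\cite[3.3.1]{De1}.
\item\label{fact:gos} If $\mathscr{F}$ is tamely ramified at infinity, then $\dim H^1_c(C_{\overline{\Field}_q},\mathscr{F})\leq b(C)\on{rank}\mathscr{F}$. This follows from the Grothendieck--Ogg--Shafarevich formula, since $H^0_c=0$ and $\dim H^2_c\leq\on{rank}\mathscr{F}$.
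\end{enumerate}

\begin{prp}\label{prp:curve}
For every $r$, there are $c_r>0$ and $0<\eta_r\leq 1$ with the following property. Let $\Ls$ be an $\ell$-adic local system of rank $r$ on $C$, which is tame at infinity and is not quasi-unipotent on $C_{\overline{\Field}_q}$. Then any given polynomial is the Frobenius polynomial of $\Ls$ at no more than
\[
 c_r\bigl(1+b(C)\bigr)q^{1-\eta_r}
\]
points of $C(\Field_q)$.
\end{prp}
\begin{proof}
Some irreducible constituent $\mathscr{F}$ of $\Ls\otimes\overline{\Rat}_\ell$ has infinite geometric monodromy, since otherwise $\Ls$ would be quasi-unipotent. The Frobenius polynomial of $\Ls$ at a point leaves at most $2^r$ possibilities for that of $\mathscr{F}$. So it is enough to prove the bound for $\mathscr{F}$. After a twist, we may assume that $\mathscr{F}$ has determinant of finite order and is pure of weight $0$. Let $s\leq r$ be its rank.

Let $\mathsf{G}_0\subset\mathsf{G}\subset\on{GL}_s(\Comp)$ be the Zariski closures of the geometric and arithmetic monodromy groups. The group $\mathsf{G}$ is reductive, the quotient $\mathsf{G}/\mathsf{G}_0$ is commutative, and $\mathsf{G}_0^\circ$ is semi-simple and non-trivial. The connected center of $\mathsf{G}^\circ$ maps to $\mathsf{G}/\mathsf{G}_0$ with finite kernel, so it is central in $\mathsf{G}$. It therefore consists of scalars, and it is trivial because the determinant has finite order. Thus $\mathsf{G}^\circ$ is semi-simple, and so equals $\mathsf{G}_0^\circ$.

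After conjugation, we may assume that $\mathsf{K}=\mathsf{G}\cap\on{U}(s)$ is a maximal compact subgroup of $\mathsf{G}$. The elements $\Fr_z$, for $z\in C(\Field_q)$, lie in a single coset $\gamma\mathsf{G}_0$. Set $\mathsf{K}_1=\mathsf{K}\cap\gamma\mathsf{G}_0$, and give it its invariant probability measure. It is a finite union of cosets $u\mathsf{K}^\circ$, to each of which~\eqref{lem:smallball} applies.

Let $\Lambda$ be an algebraic representation of $\on{GL}_s$, with character $\chi_\Lambda$. Averaging over $\mathsf{K}\cap\mathsf{G}_0$ projects onto the $\mathsf{G}_0$-invariants of $\Lambda$, which map isomorphically to the coinvariants. So the trace of $\gamma$ on the coinvariants is $\int_{\mathsf{K}_1}\chi_\Lambda$. The sheaf $\Lambda(\mathscr{F})$ is tame and pure of weight $0$. The trace formula and~\eqref{facts} therefore give
\begin{equation}\label{eqn:deligne}
 \Bigl|\sum_{z\in C(\Field_q)}\chi_\Lambda(\Fr_z)-q\int_{\mathsf{K}_1}\chi_\Lambda\Bigr|\leq b(C)\dim\Lambda\cdot\sqrt{q}.
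\end{equation}

By purity, we may assume that the given polynomial is the characteristic polynomial of some $a\in\on{U}(s)$. For an integer $J\geq 1$, expand
\[
 (1-\varphi_a)^J=\sum_\Lambda c_\Lambda\chi_\Lambda
\]
in irreducible characters of $\on{U}(s)$. The left side is bounded by $1$, so $|c_\Lambda|\leq 1$. The highest weights that occur have all their entries in $[-J,J]$. There are at most $(2J+1)^s$ of them, and Weyl's formula gives $\dim\Lambda\leq(2J+1)^{s(s-1)/2}$ for each. Hence $\sum|c_\Lambda|\dim\Lambda\leq(2J+1)^{r^2}$.

Each $\Fr_z$ has the eigenvalues of a unitary matrix. So $\sum c_\Lambda\chi_\Lambda(\Fr_z)$ is always non-negative, and it equals $1$ at the points to be counted. By~\eqref{eqn:deligne} and~\eqref{lem:smallball}, the number of those points is at most
\[
 cqJ^{-\alpha}+b(C)(2J+1)^{r^2}\sqrt{q}.
\]
The choice $J=\lceil q^{1/4r^2}\rceil$ proves the proposition.
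\end{proof}

\section{Families of curves with good reduction}\label{sec:pencil}

In this section, we show that a variety determined by points of small height is swept out by curves to which~\eqref{prp:curve} applies at all but a few primes.

\subsection{Fundamental groups of fibers}

\subsubsection{}\label{tame}
We recall Grothendieck's specialization theorem in the form that we need; cf.~\cite[XIII, 2.3, 2.9, 2.10]{SGA1}. Let $\mathcal{B}$ be a connected, regular, noetherian scheme whose generic point has characteristic $0$. Let $\mathcal{U}$ be the complement in $\Pj^1_{\mathcal{B}}$ of a closed subscheme that is finite \'etale over $\mathcal{B}$. Then, for every geometric point $b$ of $\mathcal{B}$:
\begin{itemize}
\item Every finite \'etale cover of $\mathcal{U}$ restricts to a tame cover of $\mathcal{U}_b$.
\item The image of $\pi_1(\mathcal{U}_b)\to\pi_1(\mathcal{U})$ is a normal subgroup, which does not depend on $b$.
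\end{itemize}

\subsubsection{}\label{zariski}
Let $\Delta\in\Comp[s_1,\dots,s_m]$ be monic in $s_m$, and let $U\subset\Aff^m_{\Comp}$ be the complement of its zero locus. The projection $U\to\Aff^{m-1}_{\Comp}$ that forgets $s_m$ is smooth and surjective with connected fibers. By~\cite[Lemma 1.5]{No}, the sequence
\[
 \pi_1(U_b)\to\pi_1(U)\to\pi_1(\Aff^{m-1}_{\Comp})=1
\]
is exact for general $b$. So the first map is surjective.

\subsection{Equations of small height}

\subsubsection{}\label{setup}
The following notation will be in force until the end of \S\ref{sec:sieve}. Set $\Rg=\Rg_F[1/N]$, with $\ell\mid N$. Let $\mathcal{V}\subset\Aff^n_{\Rg}$ be a closed subscheme with generic fiber $V$, and let $\Ls$ be an $\ell$-adic local system of rank $r$ on $\mathcal{V}$. Fix $\delta\geq 1$ and $T\geq 2$. Suppose that we are given:
\begin{itemize}
\item An irreducible closed subvariety $W\subset V_{\Fb}$, of dimension $m$ and degree at most $\delta$, on which $\Ls$ is not quasi-unipotent;
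\item A set $\Sigma$ of $F$-rational points of $W$, with $h(x)\leq T$ for all $x\in\Sigma$.
\end{itemize}

A quantity is \defnword{moderate} if it is at most $c(\delta T)^\kappa$, where $\kappa$ depends only on $(n,r)$, and $c$ only on $(n,r,F,N)$. A polynomial over $F$ in at most $n$ variables is \defnword{moderate} if its degree and the logarithmic heights of its coefficients are moderate.

Such a polynomial has a moderate number of coefficients. Estimating place by place, we see that the product, resultant and partial derivatives of moderate polynomials are moderate. So is the result of a linear substitution with moderate integer coefficients. The value of a moderate polynomial at a point of moderate logarithmic height has moderate logarithmic height. Finally, a factor of a non-zero moderate polynomial is moderate, once it is scaled to have a coefficient equal to $1$. This last fact is Gelfond's inequality~\cite[Theorem 1.6.13]{BG}.

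\subsubsection{}\label{interpolation}
\emph{For the rest of this section, we assume that every polynomial over $\Fb$ of degree at most $\delta$ that vanishes on $\Sigma$ also vanishes on $W$.}

Since $W$ is the common zero locus of polynomials of degree at most $\delta$, it is then stable under $\Gal(\Fb/F)$. We view it as a geometrically irreducible variety over $F$.

Number the coordinates so that $x_1,\dots,x_m$ are algebraically independent on $W$. For $i>m$, let $P_i(x_1,\dots,x_m,x_i)$ be the irreducible polynomial over $\Fb$ that vanishes on $W$. It is unique up to a scalar and involves $x_i$. Its degree $d_i$ is at most $\delta$, since degrees do not increase under projection.

\begin{lem}\label{lem:equations}
Each $P_i$ can be scaled to be a moderate polynomial over $F$.
\end{lem}
\begin{proof}
Consider the polynomials in $x_1,\dots,x_m,x_i$ of degree at most $d_i$ that vanish on $\Sigma$. By~\eqref{interpolation}, they form the line spanned by $P_i$. So the coefficient vector of $P_i$ spans the kernel of a matrix with $t\leq(\delta+1)^n$ columns, each of whose rows lists monomials of degree at most $\delta$ in the coordinates of a point of $\Sigma$. By Cramer's rule, we may take the coefficients to be minors of this matrix, up to sign. Such a minor has logarithmic height at most $t\delta T+\log t!$.
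\end{proof}

\subsection{Construction of the family}

\subsubsection{}
Set
\[
 \Delta_0=\prod_{i>m}\on{Res}_{x_i}\bigl(P_i,\partial P_i/\partial x_i\bigr)\in F[x_1,\dots,x_m].
\]
Up to sign, each factor is the product of the leading coefficient and the discriminant of $P_i$ as a polynomial in $x_i$. In particular, $\Delta_0\neq 0$, and the equations $P_i=0$ define a finite \'etale cover of the locus $\Delta_0\neq 0$ in $\Aff^m$. The part $W^\circ$ of $W$ above this locus is closed in the cover and has dimension $m$, so it is a connected component of the cover. The polynomial $\Delta_0$ is not constant, for otherwise $W_{\Fb}$ would be isomorphic to $\Aff^m_{\Fb}$, which is simply connected.

Let $\Delta$ be the product of the distinct irreducible factors of $\Delta_0$. Choose integers $0\leq c_j\leq\deg\Delta$ such that the top degree form of $\Delta$ does not vanish at $(c_1,\dots,c_{m-1},1)$. From now on, we use the coordinates
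\[
 s_j=x_j-c_jx_m\quad(j<m),\qquad s_m=x_m
\]
on $\Aff^m$. We scale $\Delta$ so that it is monic in $s_m$. Let $R\in F[s_1,\dots,s_{m-1}]$ be its discriminant with respect to $s_m$; it is non-zero because $\Delta$ is square-free. The polynomials $P_i$, $\Delta_0$, $\Delta$ and $R$ are all moderate in the new coordinates.

\subsubsection{}\label{pencil}
Let $\Rg'\supset\Rg$ be the subring of $F$ obtained by inverting every prime at which some non-zero coefficient of $\Delta_0$, $\Delta$ or one of the $P_i$ is not a unit. By~\eqref{product}, the number of primes inverted is moderate. By Gauss's lemma, $\Delta_0$ divides a power of $\Delta$ in $\Rg'[s_1,\dots,s_m]$. Set
\[
 \mathcal{B}=\Spec\Rg'[s_1,\dots,s_{m-1},R^{-1}],\qquad\mathcal{U}=\Spec\Rg'[s_1,\dots,s_m,(R\Delta)^{-1}].
\]
Then $\mathcal{U}\to\mathcal{B}$ is as in~\eqref{tame}.

The equations $P_i=0$ define a finite \'etale cover $\mathcal{Y}\to\mathcal{U}$, which is a locally closed subscheme of $\Aff^n_{\Rg'}$. It is regular and flat over $\Rg'$. So the closure $\mathcal{W}$ of $W\cap\mathcal{Y}_F$ in $\mathcal{Y}$ is a connected component of $\mathcal{Y}$. It is contained in $\mathcal{V}_{\Rg'}$, and it is finite \'etale over $\mathcal{U}$ of degree at most $\delta$.

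\begin{prp}\label{prp:pencil}
Let $b$ be any geometric point of $\mathcal{B}$. Then $\mathcal{W}_b$ is a smooth, affine, connected curve with $-\chi_c(\mathcal{W}_b)\leq\delta\deg\Delta$. The restriction of $\Ls$ to $\mathcal{W}_b$ is tame at infinity and is not quasi-unipotent.
\end{prp}
\begin{proof}
Apply the first assertion of~\eqref{tame} to $\mathcal{W}$ and to its finite \'etale covers. We find that $\mathcal{W}_b\to\mathcal{U}_b$ and $\Ls\vert_{\mathcal{W}_b}$ are tame. Since $\chi_c(\mathcal{U}_b)=1-\deg\Delta$, the bound on the Euler characteristic follows.

Let $\Pi'\subset\Pi=\pi_1(\mathcal{U})$ be the open subgroup attached to $\mathcal{W}$, and let $\Pi_0\subset\Pi$ be the normal subgroup from~\eqref{tame}. The curve $\mathcal{W}_b$ is connected if and only if $\Pi_0\Pi'=\Pi$. In that case, the monodromy group of $\Ls$ on it is the image of $\Pi_0\cap\Pi'$. Neither statement involves $b$. So we may take $b$ to be a general complex point of $\mathcal{B}$.

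For such a point, \eqref{zariski} shows that $\pi_1(\mathcal{U}_b)$ surjects onto the fundamental group of the locus $\Delta\neq 0$ in $\Aff^m_{\Comp}$. The variety $W^\circ_{\Comp}$ is a connected finite \'etale cover of this locus. Therefore $\mathcal{W}_b$ is connected, and $\pi_1(\mathcal{W}_b)$ surjects onto $\pi_1(W^\circ_{\Comp})$. The latter surjects onto the fundamental group of the smooth locus of $W_{\Comp}$, on which $\Ls$ is not quasi-unipotent.
\end{proof}

\section{The sieve}\label{sec:sieve}

\subsection{An auxiliary polynomial}

\subsubsection{}
For $Q\geq 2$, let $\mathcal{P}(Q)$ consist of one prime of $F$ above each rational prime $p\in(Q,2Q]$ that splits completely in $F$. By the Chebotarev density theorem, there is $c_F>0$ such that $\#\mathcal{P}(Q)\geq c_FQ/\log Q$ for all large $Q$.

\begin{lem}\label{lem:sieve}
Fix $m\geq 1$ and $0<\eta\leq 1$, and let $Q$ be large in terms of $F$, $m$ and $\eta$. For each $\qf\in\mathcal{P}(Q)$, let $\Omega_{\qf}\subset(\Rg_F/\qf)^m$ be a set with at most $Q^{m-\eta}$ elements. Then there is a non-zero $f\in\Int[s_1,\dots,s_m]$, of degree at most $Q$, that vanishes at every $a\in F^m$ with the following two properties:
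\begin{enumerate}
\item $h(a)\leq Q^{\eta/4m}$;
\item For at least half of the $\qf\in\mathcal{P}(Q)$, the point $a$ is integral at $\qf$ and reduces into $\Omega_{\qf}$.
\end{enumerate}
\end{lem}
\begin{proof}
Set $k=\lfloor Q^{1-\eta/2m}\rfloor$ and $A=\lceil\exp(3Q^{1-\eta/2})\rceil$. Consider the polynomials of degree at most $k$ in each variable with coefficients in $\{0,1,\dots,A\}$. Since $(k+1)^m\geq Q^{m-\eta/2}$, there are more than $\exp(3Q^{m+1-\eta})$ of them.

Attach to each polynomial its values modulo $\qf$ at all points of $\Omega_{\qf}$, for all $\qf\in\mathcal{P}(Q)$. Since $\sum_{p\leq 2Q}\log p\leq 3Q$, there are at most $\exp(3Q^{m+1-\eta})$ possible collections of values. So two of the polynomials have the same values. Let $f$ be their difference. Its degree is at most $mk\leq Q$.

If $a$ has the first property, then
\[
 h(f(a))\leq\log A+m\log(k+1)+mk\,h(a)=O\bigl(Q^{1-\eta/4m}\bigr).
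\]
If it also has the second, and $f(a)\neq 0$, then~\eqref{product} gives
\[
 2[F:\Rat]\,h(f(a))\geq\tfrac{1}{2}\#\mathcal{P}(Q)\log Q\geq\tfrac{1}{2}c_FQ.
\]
For large $Q$, these are incompatible.
\end{proof}

\subsection{Lowering the dimension}

\begin{prp}\label{prp:cut}
In the situation of~\eqref{setup}, suppose that there is a representation $\rho$ with $\rho_x^{\mathrm{ss}}\simeq\rho$ for all $x\in\Sigma$. Then there is a polynomial over $\Fb$ of moderate degree that vanishes on $\Sigma$ but not on $W$.
\end{prp}
\begin{proof}
If the assumption of~\eqref{interpolation} fails, there is such a polynomial of degree at most $\delta$. So we may suppose that it holds, and use the constructions of \S\ref{sec:pencil}. Let $\Sigma'\subset\Sigma$ be the set of points at which $R\Delta$ does not vanish. For $x\in W$, write $s(x)$ for its projection to $\Aff^m$. We will apply~\eqref{lem:sieve} with $\eta=\eta_r/2$ and a parameter $Q$ to be chosen below.

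Let $\qf\in\mathcal{P}(Q)$ have residue field $\Field_p$. If $\qf$ is inverted in $\Rg'$, or if $\rho$ is ramified at $\qf$, set $\Omega_{\qf}=\emptyset$. Otherwise, let $\Omega_{\qf}\subset\Field_p^m$ be the projection of the set of $\Field_p$-points of $\mathcal{W}$ above $\qf$ whose Frobenius polynomial is the characteristic polynomial of $\rho(\Fr_{\qf})$.

There are at most $p^{m-1}$ $\Field_p$-points of $\mathcal{B}$ above $\qf$. By~\eqref{prp:pencil}, we can apply~\eqref{prp:curve} to the fiber of $\mathcal{W}$ over each of them. This gives
\begin{equation}\label{eqn:omega}
 \#\Omega_{\qf}\leq c_r(2+\delta\deg\Delta)(2Q)^{m-\eta_r}.
\end{equation}

Fix $x\in\Sigma'$. Say that $\qf$ is \emph{bad for $x$} if it is inverted in $\Rg'$, or if $x$ is not integral at $\qf$, or if $(R\Delta)(s(x))$ is not a unit at $\qf$. By~\eqref{product}, the number of primes that are bad for $x$ is moderate.

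Suppose that $\qf\in\mathcal{P}(Q)$ is not bad for $x$. Then $x$ extends to a point of $\mathcal{Y}$, and hence of $\mathcal{W}$, over the local ring at $\qf$. So $\rho_x$ and $\rho$ are unramified at $\qf$, and the Frobenius polynomial at the reduction of $x$ is that of $\rho(\Fr_{\qf})$. In other words, $s(x)$ reduces into $\Omega_{\qf}$.

Now choose $Q$ large enough for~\eqref{lem:sieve}, and such that:
\begin{itemize}
\item The right side of~\eqref{eqn:omega} is at most $Q^{m-\eta}$;
\item $h(s(x))\leq Q^{\eta/4m}$ for all $x\in\Sigma'$;
\item For each $x\in\Sigma'$, at most $\frac{1}{2}\#\mathcal{P}(Q)$ primes are bad for $x$.
\end{itemize}
Each condition holds once $Q$ exceeds a moderate quantity, so we can take $Q$ to be moderate. We obtain a non-zero $f\in\Int[s_1,\dots,s_m]$ of degree at most $Q$ that vanishes on $s(\Sigma')$. Then $fR\Delta$ has moderate degree and vanishes on $\Sigma$. It does not vanish on $W$, because $s_1,\dots,s_m$ are algebraically independent there.
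\end{proof}

\section{Counting points}\label{sec:counting}

\subsection{Rational points with a given representation}

\begin{proof}[Proof of Theorem~\ref{main}]
An integral $F$-variety of dimension $e$ has a dense open that is isomorphic to a principal open in a hypersurface of $\Aff^{e+1}$, and hence to a closed subvariety of $\Aff^{e+2}$. So $V$ is a finite union of locally closed subvarieties $V'$, each of which embeds as a closed subvariety of $\Aff^{\dim V+2}_F$. After enlarging $N$, the inclusion $V'\to V$ extends to a map from the closure of $V'$ in $\Aff^{\dim V+2}_{\Rg}$ to the model that carries $\Ls$.

The logarithmic height in the new embedding is bounded by a linear function of the old one. The degree of a subvariety in the old embedding is at most a constant times its degree in the new one. Quasi-unipotence is unaffected by passage to a dense open. We may therefore assume that $V$ and $\Ls$ are as in~\eqref{setup}, with $n$ bounded in terms of the dimension of the original variety.

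Set $T=2+\log B$, and let $\Sigma$ be the set in the statement. We define finite collections $\mathcal{Z}_j$ of irreducible closed subvarieties of $V_{\Fb}$, each of which covers $\Sigma$. Let $D_j$ be the sum of the degrees of the members of $\mathcal{Z}_j$.

Let $\mathcal{Z}_0$ consist of the irreducible components of $V_{\Fb}$. Given $\mathcal{Z}_j$, keep the members on which $\Ls$ is quasi-unipotent. For every other member $W$, apply~\eqref{prp:cut} to $\Sigma\cap W$ with $\delta=D_j$. Replace $W$ with the irreducible components of its intersection with the resulting hypersurface. This defines $\mathcal{Z}_{j+1}$. By B\'ezout's inequality,
\[
 D_{j+1}\leq cD_j(D_jT)^{\kappa'},
\]
where $\kappa'$ depends only on $(n,r)$, and $c$ only on $(n,r,F,N)$.

The members of $\mathcal{Z}_j$ on which $\Ls$ is not quasi-unipotent have positive dimension at most $n-j$. So there are none in $\mathcal{Z}_n$. Iterating the inequality $n$ times gives $D_n\leq c'T^\kappa$, where $\kappa$ depends only on $(n,r)$, and $c'$ is independent of $B$ and $\rho$.
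\end{proof}

\begin{rem}
Subvarieties of positive dimension cannot be excluded from the conclusion. The Kummer extension of $\Rat_\ell$ by $\Rat_\ell(1)$ on $\mathbb{G}_m$ has infinite monodromy, but all of its stalks have the same semi-simplification.
\end{rem}

\subsection{Integral points}

\subsubsection{}\label{faltings}
We recall Faltings's lemma; cf.~\cite{Fa} and~\cite[Th\'eor\`eme 3.1]{De2}. Given $F$, $N$, $\ell$ and $r$, there is a finite set of primes of $F$, not dividing $N$, with the following property: A semi-simple representation $\Gal(\Fb/F)\to\on{GL}_r(\Rat_\ell)$ that is unramified outside $N$ is determined up to isomorphism by its Frobenius traces at these primes.

\begin{corollary}\label{cor:integral}
Let $V$ and $\Ls$ be as in Theorem~\ref{main}, and let $\mathcal{V}$ be any model of $V$ over $\Rg_{F,S}$. Then the points of $\mathcal{V}(\Rg_{F,S})$ of height at most $B$ lie on at most $c(\log B)^\kappa$ irreducible closed subvarieties of $V_{\Fb}$ on which $\Ls$ is quasi-unipotent. Here $\kappa=\kappa(\dim V,r)$, and $c$ is independent of $B$.
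\end{corollary}
\begin{proof}
Any two models become isomorphic after inverting finitely many primes, and inverting primes can only add integral points. So we may assume that $\Rg_{F,S}=\Rg_F[1/N]$ and that $\Ls$ is defined on $\mathcal{V}$.

For an integral point $x$ and a prime $\qf\nmid N$, the representation $\rho_x$ is unramified at $\qf$. Its Frobenius trace there depends only on the image of $x$ in the finite set $\mathcal{V}(\Rg_F/\qf)$. By~\eqref{faltings}, the $\rho_x^{\mathrm{ss}}$ fall into finitely many isomorphism classes. Apply Theorem~\ref{main} to each of them.
\end{proof}

\begin{lem}\label{lem:hodge}
Suppose that $\Ls$ becomes, over $\Comp$, the $\ell$-adic local system of a polarizable variation of $\Int$-Hodge structures. If $\Ls$ is quasi-unipotent on an irreducible subvariety $Z$, then the Hodge filtration is parallel along the smooth locus of $Z$. In particular, $Z$ lies in a fiber of the period map.
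\end{lem}
\begin{proof}
The monodromy representation on the smooth locus of $Z$ is semi-simple~\cite[Theorem 7.25]{Sc}. So its Zariski closure is reductive with unipotent identity component, and is therefore finite. The local system becomes constant on a finite \'etale cover. There, the Hodge filtration is constant by the theorem of the fixed part~\cite[Theorem 7.22]{Sc}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{families}]
After inverting finitely many primes, including those above $\ell$, the map $f$ extends to a smooth proper map over $\mathcal{V}$. Then $R^if_*\Rat_\ell$ is an $\ell$-adic local system on this model. Apply~\eqref{cor:integral} and~\eqref{lem:hodge}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{hypersurfaces}]
Let $\mathcal{V}$ be the open subscheme of the projective space of forms over $\Int$ that parameterizes smooth hypersurfaces. Let $\Ls$ be the middle $\ell$-adic cohomology of the universal hypersurface over $\mathcal{V}[1/\ell]$.

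The orbits of $\on{PGL}_{n+1}(\Comp)$ in $\mathcal{V}(\Comp)$ are closed, and the stabilizers are finite. Under our hypothesis on $(n,d)$, the infinitesimal Torelli theorem~\cite{Gr} says that the kernel of the differential of the period map is the tangent space to the orbit. So, by~\eqref{lem:hodge}, an irreducible subvariety on which $\Ls$ is quasi-unipotent lies in a single orbit. The first assertion now follows from~\eqref{cor:integral}.

The cohomology of a smooth hypersurface outside the middle degree is that of projective space. So its zeta function determines the Frobenius polynomials of $\rho_x$ at almost all primes. By the Chebotarev density theorem, it determines $\rho_x^{\mathrm{ss}}$. The second assertion then follows from Theorem~\ref{main}.
\end{proof}

\subsection{Shimura varieties}

\subsubsection{}\label{adjoint}
For the existence and basic properties of canonical models, cf.~\cite{Mi}. The tower of Shimura varieties above $\Sh_K$ is a pro-finite \'etale Galois cover, whose group is the quotient of $K$ by a subgroup of the center of $G(\Aff_f)$. The adjoint action of $K$ on $\on{Lie}(G^{\ad})\otimes\Rat_\ell$ therefore defines an $\ell$-adic local system $\Ls$ on $\Sh_K$, of rank $\dim G^{\ad}$. Over $\Comp$, it comes from a polarizable variation of $\Int$-Hodge structures whose period map is an immersion. By~\eqref{lem:hodge}, the only irreducible subvarieties on which $\Ls$ is quasi-unipotent are points.

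Every connected component of $\Sh_{K,F}$ contains a special point. By the reciprocity law, the Galois representation at such a point is abelian after a finite extension. It is therefore unramified at almost all primes~\cite[III.2.2]{Se}. By~\eqref{lem:extension}, $\Ls$ extends to a model of $\Sh_{K,F}$ over $\Rg_F[1/N]$, for some $N$.

\begin{proof}[Proof of Theorem~\ref{shimura}]
The first assertion follows from~\eqref{adjoint} and~\eqref{cor:integral}, since $\dim\Sh_K\leq\dim G^{\ad}$. If $G^{\ad}$ is anisotropic, then $\Sh_K$ is projective. We can then take $\mathcal{S}$ to be projective, in which case $\mathcal{S}(\Rg_{F,S})=\Sh_K(F)$.
\end{proof}

\appendix
\section{}

\subsection{Sublevel sets}

\begin{lem}\label{lem:sublevel}
Let $M$ be a compact, connected, real analytic Riemannian manifold of positive dimension. Let $\Phi$ be a compact set of non-zero elements in a finite dimensional space of real analytic functions on $M$. Then there are $c,\beta>0$ such that
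\[
 \on{vol}\{z\in M:\;|\varphi(z)|\leq\varepsilon\}\leq c\varepsilon^\beta
\]
for all $\varphi\in\Phi$ and $0<\varepsilon\leq 1$.
\end{lem}
\begin{proof}
By compactness, it is enough to prove such a bound near each point $(\varphi_0,z_0)$ of $\Phi\times M$. The Taylor series of $\varphi_0$ at $z_0$ is non-zero. So, in suitable coordinates, $\partial_1^j\varphi_0(z_0)\neq 0$ for some $j\geq 0$. Hence there are $\mu>0$ and a box around $z_0$ on which $|\partial_1^j\varphi|\geq\mu$, for all $\varphi$ near $\varphi_0$.

If $j=0$, the sublevel set misses the box when $\varepsilon<\mu$. Suppose that $j\geq 1$, and that the sublevel set meets some segment of the box in the first coordinate direction in a set of length $L>0$. This set contains $j+1$ points at mutual distance at least $L/(j+1)$. Their $j^{\text{th}}$ divided difference and the mean value theorem give
\[
 \mu/j!\leq(j+1)\,\varepsilon\,\bigl((j+1)/L\bigr)^j.
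\]
So $L=O(\varepsilon^{1/j})$, and we conclude by Fubini's theorem.
\end{proof}

\subsection{An extension lemma}

The next result is well known; cf.~\cite[Proposition 4.1]{LZ}.

\begin{lem}\label{lem:extension}
Let $\Ls$ be an $\ell$-adic local system on a smooth, connected $F$-variety $V$. Suppose that its stalk at some closed point $x_0$ is unramified at almost all primes. Then $\Ls$ extends to a model of $V$ over $\Rg_F[1/N]$, for some $N$.
\end{lem}
\begin{proof}
Choose a finite \'etale cover $V'\to V$ on which $\Ls$ has pro-$\ell$ monodromy. We can arrange that $V'$ is geometrically connected over a number field $F'$ and has an $F'$-point $x'_0$ above $x_0$. Spread the cover out to a finite \'etale cover $\mathcal{V}'\to\mathcal{V}$ of smooth models over $\Rg_F[1/N]$, with $\ell\mid N$. After enlarging $N$, we may assume that:
\begin{itemize}
\item $\mathcal{V}'$ is the complement of a relative normal crossings divisor in a smooth proper $\Rg_{F'}[1/N]$-scheme;
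\item $x'_0$ extends to a section of $\mathcal{V}'$, and the stalk of $\Ls$ at $x'_0$ is unramified outside $N$.
\end{itemize}

Let $A$ be the strict henselization of $\Rg_{F'}$ at a prime not dividing $N$, and let $I$ be the inertia group. The point $x'_0$ identifies the fundamental group of the generic fiber of $\mathcal{V}'_A$ with $\pi_1(V'_{\Fb})\rtimes I$, where the base change is from $F'$. The subgroup $I$ acts trivially on $\Ls$ and maps trivially to $\pi_1(\mathcal{V}'_A)$. By~\cite[XIII, 2.9]{SGA1}, the map $\pi_1(V'_{\Fb})\to\pi_1(\mathcal{V}'_A)$ induces an isomorphism of maximal pro-$\ell$ quotients. So $\Ls$ extends over $\mathcal{V}'_A$.

It follows that $\Ls$ is unramified at every point of codimension $1$ in $\mathcal{V}$. By the purity of the branch locus, it extends over $\mathcal{V}$.
\end{proof}

\end{document}
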